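\documentclass[12pt]{amsart}
\usepackage[text={400pt,640pt},centering]{geometry}
\usepackage{amssymb,esint,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Tm}{\mathbb{T}^m}
\newcommand{\Sd}{\mathbb{S}^d}
\newcommand{\ep}{\varepsilon}
\newcommand{\DC}{D^2_{\C}}
\newcommand{\Fb}{\overline F}
\newcommand{\Gb}{\overline G}
\newcommand{\Osc}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Bounded correctors in nonlinear quasiperiodic homogenization]{Bounded correctors for quasiperiodic fully nonlinear and Monge--Amp\`ere equations}
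\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth, concave, uniformly elliptic equations with Diophantine quasiperiodic coefficients have smooth quasiperiodic correctors. No smallness is assumed. This extends to fully nonlinear equations a theorem proved by Kozlov in 1978 for linear equations in divergence form. We reach the same conclusion for the complex and real Monge--Amp\`ere equations. This gives Yau's theorem on Diophantine linear foliations of tori, and extends the Liouville theorem of Caffarelli and Li from periodic to quasiperiodic data. The Diophantine condition cannot be weakened. The proof combines the iterated differences of Armstrong, Gloria and Kuusi with a large-scale estimate for the linearized equation, which we derive from unique ergodicity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and summary of results}
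This paper concerns elliptic equations
\begin{equation}\label{e.pde}
F(D^2u,Mx)=0\qquad\mbox{in } U\subseteq\Rd ,
\end{equation}
where $M:\Rd\to\R^m$ is linear and the second argument of $F$ lives on the torus $\Tm=\R^m/\Z^m$. We also consider the Monge--Amp\`ere equations $\det D^2u=f(Mx)$ and $\det(u_{z_j\bar z_k})=f(Mz)$. Given a symmetric matrix $P$, a \emph{bounded corrector} is a bounded function $v$ such that $F(P+D^2v,Mx)$ is constant in $\Rd$. Bounded correctors lead to rates of homogenization and to the classification of entire solutions.

For periodic coefficients the theory is well developed. Correctors were constructed by Evans~\cite{E} for uniformly elliptic equations, and Kim and Lee~\cite{KL} used them to obtain expansions to higher order. For the complex Monge--Amp\`ere equation their existence is Yau's theorem~\cite{Y} on a flat torus; for the real one see Li~\cite{Li}. Caffarelli and Li~\cite{CL} proved that every entire convex solution of $\det D^2u=f$, with $f$ smooth, positive and periodic, is a quadratic polynomial plus a periodic function. This has been extended to rough periodic data~\cite{LL,JLTT} and, recently, a complex counterpart has been obtained~\cite{HT}.

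For quasiperiodic coefficients, the corrector equation lifts to an equation on $\Tm$ which is elliptic only along the leaves $\theta+M\Rd$. Small divisors then appear. Kozlov~\cite{K} overcame them for linear equations in divergence form, under a Diophantine condition. Armstrong, Gloria and Kuusi~\cite{AGK} gave a different proof which allows some non-quasiperiodic coefficients. Niu, Wang, Xu and Zhuge~\cite{NWXZ} have found sharp smoothness requirements. All of these results are linear. For nonlinear equations, there are homogenization theorems and error estimates which avoid exact correctors~\cite{CSW,LS,CS}, and there are KAM theorems, such as~\cite{Mo}, which start from a sufficiently accurate approximate solution. To our knowledge, the existence of bounded correctors for~\eqref{e.pde} without a smallness assumption has remained open. We prove it here.

Our argument follows the scheme of~\cite{AGK}, which has three parts.
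\begin{enumerate}
\item[(I)] Regularize the corrector equation by a zeroth-order term $\lambda v$, and take iterated differences between translates of the solution. Each one solves a linear equation whose source involves only differences of lower order.
\item[(II)] Estimate these by large-scale regularity theory. The loss is $\lambda^{-\alpha}$ with $\alpha$ arbitrarily small, whatever the order. Differences of high order then pay for the small divisors.
\item[(III)] Remove the loss by comparing different values of $\lambda$.
\end{enumerate}
As the hull of our coefficients is a torus, we take the differences in infinitesimal form, as derivatives in the phase $\theta$.

For a nonlinear equation, step (II) appears to be circular. The coefficients of the linear equation in (I) depend on $D^2v$. The regularity theory used in~\cite{AGK} needs a modulus of almost periodicity for them, and this is what we are trying to obtain. We break the circle with two observations. First, an estimate with loss $\lambda^{-\alpha}$ requires only that the empirical distributions of the coefficients on large balls have ergodic limits. Second, the possible limits of $D^2v$ form a uniquely ergodic system. This follows from Lin's $W^{2,\delta}$ estimate~\cite{Lin}, which holds for measurable coefficients. Homogenization of linearized equations was used earlier by Armstrong, Ferguson and Kuusi~\cite{AFK}, for random equations in divergence form.

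The Monge--Amp\`ere equations pose one more problem. Yau's second derivative estimate depends on the oscillation of $v$, which we control only at the very end. We replace this dependence by a large-scale estimate, based on the stability of solutions under perturbations of the density which are small in $W^{-1,\infty}$.

\subsection{Quasiperiodicity and assumptions}
We assume, except in Section~\ref{s.examples}, that there are $K,\tau\geq1$ such that
\begin{equation}\label{e.D}
|M^tk|\geq K^{-1}|k|^{-\tau}\qquad\mbox{for every } k\in\Z^m\setminus\{0\}.
\end{equation}
Almost every $M$ has this property. It implies that every leaf is equidistributed in~$\Tm$.

For a function $\varphi$ on $\Tm$, we write $\langle\varphi\rangle$ for its mean and $\partial_\theta\varphi$ for its full gradient. The symbols $D\varphi$, $D^2\varphi$ and $\Delta\varphi=\tr D^2\varphi$ denote derivatives \emph{along the leaves}, that is, derivatives of $x\mapsto\varphi(\theta+Mx)$ at $x=0$. When $\Rd=\C^n$, we write $\DC\varphi=(\varphi_{z_j\bar z_k})$ for the complex Hessian, with the same convention.

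Let $\Sd$ be the space of symmetric matrices. We assume that $F\in C^\infty(\Sd\times\Tm)$ is concave in its first argument and satisfies, for some $\Lambda\geq1$,
\begin{equation}\label{e.ue}
\Lambda^{-1}\tr N\leq F(Q+N,\theta)-F(Q,\theta)\leq\Lambda\tr N\qquad\mbox{whenever } N\geq0,
\end{equation}
and
\begin{equation}\label{e.lip}
|\partial_\theta F(Q,\theta)|\leq K(1+|Q|).
\end{equation}

\subsection{Main results}

\begin{theorem}\label{t.correctors}
Let $F$ be smooth and concave, and assume~\eqref{e.D},~\eqref{e.ue} and~\eqref{e.lip}. There exist $\Fb\in C^\infty(\Sd)$ and $\chi\in C^\infty(\Sd\times\Tm)$ such that, for every $P\in\Sd$,
\begin{equation}\label{e.cell}
F\big(P+D^2\chi(P,\theta),\theta\big)=\Fb(P)\qquad\mbox{on }\Tm .
\end{equation}
Moreover, if $c\in\R$ and $u$ is a viscosity solution of $F(D^2u,Mx)=c$ in $\Rd$ with $|u(x)|\leq C(1+|x|^2)$, then $u(x)=p(x)+\chi(D^2p,Mx)$ for a quadratic polynomial $p$ with $\Fb(D^2p)=c$.
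\end{theorem}

\begin{theorem}\label{t.complex}
Let $\Rd=\C^n$ and assume~\eqref{e.D}. For every positive $f\in C^\infty(\Tm)$ with $\langle f\rangle=1$, there exists $\chi\in C^\infty(\Tm)$, unique up to a constant, such that
\begin{equation}\label{e.CY}
I+\DC\chi>0\qquad\mbox{and}\qquad\det(I+\DC\chi)=f\qquad\mbox{on }\Tm.
\end{equation}
\end{theorem}

When $M$ is injective, this solves the Calabi problem along the leaves of the foliation of $\Tm$ by copies of $\C^n$. Nothing is lost by taking a flat background metric: by Fourier series and~\eqref{e.D}, every smooth leafwise K\"ahler form is a constant form plus $i\partial\bar\partial$ of a smooth function.

\begin{theorem}\label{t.real}
Assume~\eqref{e.D} and let $f\in C^\infty(\Tm)$ be positive. Every convex Alexandrov solution of $\det D^2u=f(Mx)$ in $\Rd$ has the form
\[
u(x)=\tfrac12x\cdot Px+b\cdot x+\chi(Mx),
\]
with $P>0$, $\det P=\langle f\rangle$, $b\in\Rd$ and $\chi\in C^\infty(\Tm)$. Every such pair $(P,b)$ occurs.
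\end{theorem}

Theorem~\ref{t.correctors} gives the rate $O(\ep)$ in homogenization by the classical argument. Let $U$ be a smooth bounded domain. Let $u^\ep$ and $u$ solve $F(D^2u^\ep,Mx/\ep)=0$ and $\Fb(D^2u)=0$ in $U$, with the same smooth boundary values. Since $\Fb$ is smooth, concave and uniformly elliptic (Lemma~\ref{l.rate}), we have $u\in C^\infty(\overline U)$. The function $u+\ep^2\chi(D^2u,Mx/\ep)$ solves the equation for $u^\ep$ with an error $O(\ep)$. The maximum principle therefore yields
\[
\|u^\ep-u\|_{L^\infty(U)}\leq C\ep .
\]

Our constants come partly from compactness and are not explicit. The smoothness of $F$ is used in an essential way, so Bellman operators with corners are not covered.

\subsection{Outline of the paper}
Section~\ref{s.ergodic} records the two consequences of~\eqref{e.D} that we need. Theorem~\ref{t.correctors} is proved in Section~\ref{s.proofs}, and Theorems~\ref{t.complex} and~\ref{t.real} in Section~\ref{s.MA}. The examples of Section~\ref{s.examples} show that~\eqref{e.D} is sharp.

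\section{Quantitative ergodic estimates for quasiperiodic functions}\label{s.ergodic}

As in~\cite{AGK}, we average along the leaves with the heat kernel $\Phi$ of $\Rd$, and write
\[
e^{t\Delta}\varphi(\theta):=\int_{\Rd}\varphi(\theta+Mx)\Phi(x,t)\,dx .
\]
Fix an integer $k_0>2\tau+m$ and set $\sigma:=1/k_0$.

\begin{lemma}\label{l.ergodic}
Every smooth function of mean zero on $\Tm$ is $\Delta$ of a smooth function. There is $C<\infty$ such that, for smooth $\varphi$,
\begin{equation}\label{e.poincare}
\|\varphi-\langle\varphi\rangle\|_{L^\infty(\Tm)}\leq C\|\Delta\varphi\|_{C^{k_0}(\Tm)},
\end{equation}
and, for Lipschitz $\varphi$ and $t\geq1$,
\begin{equation}\label{e.heat}
\|e^{t\Delta}\varphi-\langle\varphi\rangle\|_{L^\infty(\Tm)}\leq Ct^{-\sigma}\|\partial_\theta\varphi\|_{L^\infty(\Tm)}.
\end{equation}
\end{lemma}

\begin{proof}
The operator $\Delta$ multiplies the $k$th Fourier coefficient by $-4\pi^2|M^tk|^2$. The first two claims follow from~\eqref{e.D} and $\sum_{k\neq0}|k|^{2\tau-k_0}<\infty$.

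For~\eqref{e.heat}, assume that $\langle\varphi\rangle=0$ and $|\partial_\theta\varphi|\leq1$. The mollification $\varphi_s$ at scale $s\leq1$ satisfies $|\varphi-\varphi_s|\leq Cs$. By~\eqref{e.poincare}, $\varphi_s=\Delta\psi$ with $|\psi|\leq Cs^{1-k_0}$. Since $\|\Delta\Phi(\cdot,t)\|_{L^1}\leq C/t$, we get $|e^{t\Delta}\varphi|\leq C(s+s^{1-k_0}/t)$. Take $s=t^{-\sigma}$.
\end{proof}

\section{Convergence of the approximate correctors}\label{s.proofs}

Throughout the rest of the paper we write
\[
\Osc(w,r):=\inf\big\{\|w-\ell\|_{L^\infty(B_r)}:\ \ell\mbox{ affine}\big\}.
\]

\subsection{Regularity theory}
Given $L\geq1$, let $\mathcal G$ be the set of operators $G:\Sd\times\Rd\to\R$ which are concave in $Q$, satisfy~\eqref{e.ue}, and obey
\[
|G(0,x)|\leq L,\qquad|G(Q,x)-G(Q,y)|\leq L(1+|Q|)|x-y| .
\]
This is a compact metric space for locally uniform convergence. The translations $T_yG:=G(\cdot,y+\cdot)$ act on it continuously. We use four known facts. The exponents $\gamma,\delta\in(0,1)$ in them depend only on $(d,\Lambda)$.

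\smallskip
(a) If $G$ satisfies~\eqref{e.ue} and $u,u'\in C^2$, then $G(D^2u,x)-G(D^2u',x)=a(x):D^2(u-u')$ for a measurable matrix field with $\Lambda^{-1}I\leq a\leq\Lambda I$. Classical solutions of $a:D^2w=g$ in $B_1$ obey the Alexandrov--Bakelman--Pucci (ABP) maximum principle and the estimates of Krylov--Safonov and Lin,
\begin{equation}\label{e.KSL}
\|w\|_{C^{0,\gamma}(B_{1/2})}+\|D^2w\|_{L^\delta(B_{1/2})}\leq C\big(\|w\|_{L^\infty(B_1)}+\|g\|_{L^d(B_1)}\big).
\end{equation}
See~\cite[Chapters 3, 4 and 7]{CC} and~\cite{Lin}. By scaling, if $\lambda|w|+|a:D^2w|\leq b$ in $\Rd$, then
\begin{equation}\label{e.KS}
|\lambda w(x)-\lambda w(y)|\leq Cb\big(\lambda^{1/2}|x-y|\big)^\gamma .
\end{equation}

(b) If $G\in\mathcal G$, then viscosity solutions of $G(D^2w,x)=g$ in $B_1$ satisfy
\begin{equation}\label{e.EK}
\|w\|_{C^{2,\gamma}(B_{1/2})}\leq C(d,\Lambda,L)\big(1+\|w\|_{L^\infty(B_1)}+\|g\|_{C^{0,\gamma}(B_1)}\big).
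\end{equation}
This is due to Evans, Krylov and Caffarelli; see~\cite[Theorems 6.6 and 8.1]{CC}.

(c) For $G\in\mathcal G$, $N\in\Sd$ and $\mu>0$, the equation
\[
\mu\psi=G(N+D^2\psi,x)\qquad\mbox{in }\Rd
\]
has a unique bounded solution $\psi(\cdot;G,N,\mu)$, by Perron's method~\cite{IL}. It satisfies $|\mu\psi|\leq C(1+|N|)$, and it lies in $C_b^{2,\gamma}(\Rd)$ by the Krylov--Safonov estimate and (b). By comparison, $N\mapsto\mu\psi(x;G,N,\mu)$ is concave and satisfies~\eqref{e.ue}. By~\eqref{e.EK} and uniqueness, $G\mapsto\psi(0;G,N,\mu)$ is continuous.

(d) Let $\nu$ be a translation invariant, ergodic probability measure on $\mathcal G$. For each $N$ there is a constant $\Gb(N)$ such that $\mu\psi(0;G,N,\mu)\to\Gb(N)$ as $\mu\to0$, for $\nu$-almost every $G$. This is the homogenization theorem of Caffarelli, Souganidis and Wang~\cite{CSW}, applied to the equation for $\mu\psi(\mu^{-1/2}\,\cdot)$. By (c), $\Gb$ is concave and satisfies~\eqref{e.ue}.

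\smallskip
The next lemma will be used three times. It combines the compactness method of Avellaneda and Lin~\cite{AL} with the perturbed test functions of Evans~\cite{E}.

\begin{lemma}\label{l.compact}
There exists $C_0(d,\Lambda)\geq1$ with the following property. Let $G_j:\Sd\times B_1\to\R$ and $\Gb_j:\Sd\to\R$ be continuous and satisfy~\eqref{e.ue}, with $\Gb_j$ concave and $\Gb_j(0)=0$. Suppose that for each $N\in\Sd$ there are $\zeta_j^N\in C^2(B_1)$ such that
\begin{equation}\label{e.test}
\|\zeta_j^N\|_{L^\infty(B_1)}+\big\|G_j(N+D^2\zeta_j^N,\cdot)-\Gb_j(N)\big\|_{L^d(B_1)}\to0 .
\end{equation}
Let $w_j\in C^2(B_1)$ satisfy $|w_j|\leq1$ and $G_j(D^2w_j,\cdot)\to0$ in $L^d(B_1)$. Then, along a subsequence, there are quadratic polynomials $q_j$ with $\Gb_j(D^2q_j)=0$, $|D^2q_j|\leq C_0$ and
\[
\limsup_{j\to\infty}\|w_j-q_j\|_{L^\infty(B_\vartheta)}\leq C_0\vartheta^{2+\gamma}\qquad\mbox{for every }\vartheta\in(0,\tfrac12].
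\]
\end{lemma}

\begin{proof}
By (a), the functions $w_j-\zeta_j^0$ are locally equicontinuous. Along a subsequence, $w_j\to w$ and $\Gb_j\to\Gb$ locally uniformly.

We claim that $\Gb(D^2w)=0$ in the viscosity sense. Suppose that $p$ is a quadratic polynomial with Hessian $N$, that $w-p$ has a strict maximum over a closed ball $B\subset B_1$ at its center, and that $\Gb(N)<0$. Then $z_j:=w_j-p-\zeta_j^N$ solves a linear equation $a_j:D^2z_j=g_j$, and the negative part of $g_j$ tends to zero in $L^d$. The ABP principle gives $\max_Bz_j\leq\max_{\partial B}z_j+o(1)$. This contradicts the strict maximum. The supersolution property is proved in the same way.

By (b), the second-order Taylor polynomial $q$ of $w$ at $0$ satisfies $\Gb(D^2q)=0$, $|D^2q|\leq C$ and $|w-q|\leq C|x|^{2+\gamma}$ in $B_{1/2}$. By~\eqref{e.ue} there are $s_j\to0$ with $\Gb_j(D^2q+s_jI)=0$. Take $q_j:=q+\frac12s_j|x|^2$.
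\end{proof}

The \emph{empirical measure} of $G\in\mathcal G$ at scale $r$ is $\nu_{G,r}:=\fint_{B_r}\delta_{T_xG}\,dx$. We call a set $\mathcal A\subseteq\mathcal G\times[1,\infty)$ \emph{asymptotically ergodic} if it has the following two properties.
\begin{itemize}
\item If $(G,R)\in\mathcal A$ and $t\geq1$, then $(t^{-1}G(t\,\cdot,\cdot),R)\in\mathcal A$.
\item If $(G_j,R_j)\in\mathcal A$, $r_j\leq R_j$ and $r_j\to\infty$, then a subsequence of $\nu_{G_j,r_j}$ converges weakly to an invariant ergodic measure.
\end{itemize}

\begin{proposition}\label{p.soft}
Let $\mathcal A$ be asymptotically ergodic and $\alpha>0$. There exists $C(\mathcal A,\alpha)$ such that, if $(G,R)\in\mathcal A$ and $w\in C^2(B_R)$ solves $G(D^2w,x)=g$, then
\[
\Osc(w,1)\leq CR^\alpha\big(R^{-2}\|w\|_{L^\infty(B_R)}+\|g\|_{L^\infty(B_R)}+1\big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1.} Construction of test functions. Suppose that $G_j\in\mathcal G$, $r_j\to\infty$ and $\nu_{G_j,r_j}\to\nu$, with $\nu$ ergodic. Let $\Gb$ be given by (d), and fix $N$. Since $\psi(x;G,N,\mu)=\psi(0;T_xG,N,\mu)$, the continuity in (c) gives
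\[
\lim_{j\to\infty}\fint_{B_{r_j}}\big|\mu\psi(x;G_j,N,\mu)-\Gb(N)\big|^d\,dx=\int\big|\mu\psi(0;G,N,\mu)-\Gb(N)\big|^d\,d\nu(G).
\]
The right side tends to zero with $\mu$. Choose $\mu_j\to0$ so slowly that $\mu_jr_j^2\to\infty$ and that the averages on the left, with $\mu=\mu_j$, tend to zero. Then
\[
\zeta_j^N(x):=r_j^{-2}\psi(r_jx;G_j,N,\mu_j)
\]
satisfies~\eqref{e.test} for the operators $G_j(Q,r_jx)$, with $\Gb_j=\Gb$. If $G_j(0,\cdot)\to0$ uniformly, then $\nu$ is carried by operators with $G(0,\cdot)=0$, and so $\Gb(0)=0$.

\emph{Step 2.} The estimate across one scale. Fix $\vartheta\in(0,\frac12]$ with $\vartheta^{-\alpha}\geq2C_0$. Put $E(r):=r^{-2}\Osc(w,r)$ and $b:=1+\|g\|_{L^\infty}$. We claim that there is $J\geq1/\vartheta$ such that
\begin{equation}\label{e.onestep}
E(\vartheta r)\leq2C_0\max\{E(r),Jb\}\qquad\mbox{for } J\leq r\leq R .
\end{equation}
If not, there are counterexamples $(G_j,R_j,w_j,r_j)$ with $J=j\to\infty$. Let $t_j:=\max\{E_j(r_j),jb_j\}$, and let $\ell_j$ attain the infimum in $\Osc(w_j,r_j)$. Set
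\[
\widehat w_j(x):=\frac{(w_j-\ell_j)(r_jx)}{t_jr_j^2},\qquad\widehat G_j(Q,x):=\frac{G_j(t_jQ,x)}{t_j}.
\]
Then $|\widehat w_j|\leq1$ in $B_1$, and both $\widehat G_j(D^2\widehat w_j,r_jx)$ and $\widehat G_j(0,\cdot)$ tend to zero uniformly. As $(\widehat G_j,R_j)\in\mathcal A$, Step~1 and Lemma~\ref{l.compact} apply along a subsequence. They give $\Osc(\widehat w_j,\vartheta)\leq\frac12C_0\vartheta^2+C_0\vartheta^{2+\gamma}+o(1)$. This contradicts the failure of~\eqref{e.onestep}.

\emph{Step 3.} Iteration. Starting from $R$, apply~\eqref{e.onestep} until the radius $r=\vartheta^kR$ lies in $[1,J)$. Then
\[
\Osc(w,1)\leq J^2E(r)\leq J^2(2C_0)^k\max\{E(R),Jb\},
\]
and $(2C_0)^k\leq\vartheta^{-k\alpha}\leq R^\alpha$.
\end{proof}

\subsection{Uniform bounds along the leaves}
For $\lambda>0$, $P\in\Sd$ and $\theta\in\Tm$, let $v$ be the bounded solution of $\lambda v=F(P+D^2v,\theta+Mx)$ in $\Rd$. The linearization of this equation is an isomorphism from $C_b^{2,\gamma}(\Rd)$ to $C_b^{0,\gamma}(\Rd)$, by the maximum principle and Schauder theory. By the implicit function theorem, $v$ depends smoothly on $(\theta,P,\lambda)$. By uniqueness, $v(x)=V(\theta+Mx)$, where the \emph{approximate corrector} $V=V_\lambda^P$ is a smooth function of $(\theta,P,\lambda)$ satisfying
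\begin{equation}\label{e.approx}
\lambda V=F(W,\theta)\quad\mbox{on }\Tm,\qquad\mbox{where } W:=P+D^2V .
\end{equation}
We denote the linearized operator by
\[
\mathcal Lw:=\lambda w-A:D^2w,\qquad A(\theta):=\partial_QF(W(\theta),\theta).
\]
Fix an arbitrary $K_0\geq1$. In the rest of this section, estimates hold for all $\lambda\in(0,1]$, $|P|\leq K_0$ and $\theta\in\Tm$. Constants may depend on $(F,M,K_0)$.

\begin{lemma}\label{l.rate}
Let $\beta:=\frac14\min\{\sigma,\gamma\}$. There is a concave $\Fb:\Sd\to\R$ satisfying~\eqref{e.ue} such that
\begin{equation}\label{e.rate}
\|\lambda V_\lambda^P-\Fb(P)\|_{L^\infty(\Tm)}\leq C\lambda^\beta .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} We show that $|D^2V|\leq C_\alpha\lambda^{-\alpha}$ for every $\alpha>0$. Consider the pairs $(G,R)$ with $R\geq1$ and $G(Q,x)=t^{-1}F(tQ,\theta+Mx)$, where $t\geq1$ and $\theta\in\Tm$. By~\eqref{e.ue} and~\eqref{e.lip}, every sequence $t_j^{-1}F(t_j\cdot,\cdot)$ has a subsequence converging locally uniformly on $\Sd\times\Tm$ to some $F_*$. By equidistribution, the empirical measures then converge to the image of Lebesgue measure under $\theta\mapsto F_*(\cdot,\theta+M\cdot)$, which is ergodic. So this set of pairs is asymptotically ergodic.

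We have $|\lambda v|\leq C$. Proposition~\ref{p.soft}, applied to $\frac12x\cdot Px+v$ with $R=\lambda^{-1/2}$, gives $\Osc(v,1)\leq C_\alpha\lambda^{-\alpha}$. The claim follows from~\eqref{e.KS} and~\eqref{e.EK}.

\emph{Step 2.} The rate. Differentiating~\eqref{e.approx} gives $\mathcal L\partial_\theta V=(\partial_\theta F)(W,\theta)$. By Step~1,~\eqref{e.lip} and the maximum principle, $\lambda|\partial_\theta V|\leq C\lambda^{-\sigma/4}$. By~\eqref{e.KS}, $|\lambda V-e^{t\Delta}\lambda V|\leq C(\lambda t)^{\gamma/2}$. Using~\eqref{e.heat} with $t=\lambda^{-1/2}$, we obtain $\osc\lambda V\leq C\lambda^\beta$.

At a maximum point of $V_\lambda^P-V_\mu^P$, the equation gives $\lambda V_\lambda^P\leq\mu V_\mu^P$. Hence $\min\lambda V_\lambda^P\leq\max\mu V_\mu^P$ for all $\lambda$ and $\mu$. The ranges of the functions $\lambda V_\lambda^P$ therefore have a common point, which we call $\Fb(P)$. This proves~\eqref{e.rate}. Concavity and ellipticity of $\Fb$ follow from (c).
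\end{proof}

With an algebraic rate available, a Campanato iteration removes the loss in Step~1. This use of a rate goes back to~\cite{AS,ASh}; see~\cite{ALin} for linear equations in nondivergence form.

\begin{lemma}\label{l.leaf}
The function $v(x)=V_\lambda^P(\theta+Mx)$ satisfies
\begin{equation}\label{e.leaf}
\Osc(v,r)\leq Cr^{2-\beta}\quad\mbox{for all } r\geq1,\qquad\mbox{and}\qquad|D^2v|+|D^3v|\leq C .
\end{equation}
\end{lemma}

\begin{proof}
Let $u:=\frac12x\cdot Px+v$ and $R:=\lambda^{-1/2}$. Fix $\vartheta\in(0,\frac12]$ with $C_0\vartheta^\gamma\leq\frac14$.

\emph{Step 1.} We claim that there is $r_0$ with the following property. Suppose that $r_0\leq r\leq R$ and that $p$ is a quadratic polynomial with
\[
\Fb(D^2p)=\Fb(P),\qquad|D^2p-P|\leq1,\qquad\|u-p\|_{L^\infty(B_r)}\leq r^{2-\beta}.
\]
Then there is a quadratic polynomial $p'$ with
\[
\Fb(D^2p')=\Fb(P),\quad|D^2p'-D^2p|\leq C_0r^{-\beta},\quad\|u-p'\|_{L^\infty(B_{\vartheta r})}\leq(\vartheta r)^{2-\beta}.
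\]
Consider a sequence of counterexamples with $r_j\to\infty$. Put $Q_j:=D^2p_j$, $E_j:=r_j^{-\beta}$, $\mu_j:=r_j^{-2}$ and $w_j(x):=E_j^{-1}r_j^{-2}(u_j-p_j)(r_jx)$. Define
\begin{align*}
G_j(N,x)&:=E_j^{-1}\big(F(Q_j+E_jN,\theta_j+r_jMx)-\Fb(Q_j)\big),\\
\Gb_j(N)&:=E_j^{-1}\big(\Fb(Q_j+E_jN)-\Fb(Q_j)\big),\\
\zeta_j^N(x)&:=E_j^{-1}\big(\mu_jV_{\mu_j}^{Q_j+E_jN}(\theta_j+r_jMx)-\Fb(Q_j+E_jN)\big).
\end{align*}
Then $G_j(N+D^2\zeta_j^N,\cdot)-\Gb_j(N)=\zeta_j^N$. By~\eqref{e.rate}, used with $K_0+2$ in place of $K_0$, this is $O(r_j^{-\beta})$. Since $\lambda_j\leq r_j^{-2}$, we also have $G_j(D^2w_j,\cdot)=O(r_j^{-\beta})$. Let $q_j$ be given by Lemma~\ref{l.compact}. For large $j$, the polynomial $p_j+E_jr_j^2q_j(\cdot/r_j)$ has the required properties, a contradiction.

\emph{Step 2.} Iteration. By~\eqref{e.rate}, $\osc v\leq CR^{2-2\beta}$. This gives the first bound in~\eqref{e.leaf} when $r\geq R$, and also when $R\leq r_0$.

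Otherwise, start from $p_0:=\frac12x\cdot Px+v(0)$ and apply Step~1 at the radii $\rho_k:=\vartheta^kR$ as long as $\rho_k\geq r_0$. The polynomials obtained satisfy
\[
|D^2p_k-P|\leq C_0\sum_{i<k}\rho_i^{-\beta}\leq C\rho_k^{-\beta}.
\]
After enlarging $r_0$, the hypotheses of Step~1 therefore hold at the start and at every stage. It follows that $\Osc(v,\rho_k)\leq C\rho_k^{2-\beta}$. The remaining radii are covered by the monotonicity of $\Osc(v,\cdot)$.

In particular $\Osc(v,1)\leq C$ for every $\theta$. By~\eqref{e.KS} and~\eqref{e.EK}, $D^2v$ is bounded in $C^{0,\gamma}(\Rd)$. Thus $\lambda v$ is bounded in $C^2(\Rd)$. Differentiating the equation in $x$ and applying the Schauder estimate bounds $D^3v$.
\end{proof}

\subsection{The linearized equation}
For a function $g$ on $\Tm$, set
\[
|g|_\gamma:=\sup_{\theta\in\Tm}\|g(\theta+M\cdot)\|_{C^{0,\gamma}(\Rd)} .
\]
This norm measures no regularity across the leaves.

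\begin{proposition}\label{p.linear}
For every $\alpha>0$ there is $C_\alpha$ such that, for every $w\in C^\infty(\Tm)$,
\begin{equation}\label{e.linear}
|\lambda w|_\gamma+|D^2w|_\gamma\leq C_\alpha\lambda^{-\alpha}|\mathcal Lw|_\gamma .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal A$ consist of the pairs $(G,\lambda^{-1/2})$ with $G(Q,x)=A(\theta+Mx):Q$, as $(\theta,P,\lambda)$ varies. By Lemma~\ref{l.leaf}, these operators lie in $\mathcal G$ for a fixed $L$. They are invariant under $G\mapsto t^{-1}G(t\,\cdot,\cdot)$. In Steps~1 and~2 we prove that $\mathcal A$ is asymptotically ergodic. Consider $(\theta_j,P_j,\lambda_j)$ and radii $r_j\leq\lambda_j^{-1/2}$ with $r_j\to\infty$. Then $\lambda_j\to0$, and we may assume that $P_j\to P$.

\emph{Step 1.} The limit system. Let $\mathcal Y$ be the set of pairs $(\theta,H)$, where $\theta\in\Tm$ and $H:\Rd\to\Sd$ satisfies $\|H\|_{W^{1,\infty}}\leq C$. It is compact for locally uniform convergence, and $\Rd$ acts on it by
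\[
T_x(\theta,H):=(\theta+Mx,H(x+\cdot)).
\]
By~\eqref{e.leaf}, we may choose $C$ so that $y_j:=(\theta_j,W_j(\theta_j+M\cdot))$ belongs to $\mathcal Y$. Let $\mathcal X$ be the set of all subsequential limits of sequences $T_{x_j}y_j$ with $x_j\in\Rd$. This set is compact and invariant. By~\eqref{e.rate} and~\eqref{e.leaf}, each $(\theta,H)\in\mathcal X$ has the form $H=P+D^2v$, where $v\in C^2(\Rd)$ and
\begin{equation}\label{e.limit}
F(P+D^2v,\theta+Mx)=\Fb(P),\qquad\Osc(v,r)\leq Cr^{2-\beta}\quad\mbox{for } r\geq1 .
\end{equation}

\emph{Step 2.} We claim that $\mathcal X$ carries only one invariant probability measure. Let $y=(\theta,H)$ and $y'=(\theta',H')$ be in $\mathcal X$, with potentials $v$ and $v'$. By~\eqref{e.limit} and (a), the difference $v-v'$ solves a linear equation whose right side is bounded by $C|\theta-\theta'|$. Subtract an affine function and apply~\eqref{e.KSL} on $B_{2r}$. As $H$ and $H'$ are bounded, we find
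\begin{equation}\label{e.weyl}
\fint_{B_r}|H-H'|\leq C\fint_{B_r}|H-H'|^\delta\leq C\big(r^{-\beta}+|\theta-\theta'|\big)^\delta .
\end{equation}
Let $\Psi:\mathcal Y\to\R$ be a Lipschitz function of $\theta$ and of finitely many values of $H$. Such functions are dense in $C(\mathcal Y)$. By~\eqref{e.weyl},
\[
\limsup_{r\to\infty}\left|\fint_{B_r}\big(\Psi(T_xy)-\Psi(T_xy')\big)\,dx\right|\leq C_\Psi|\theta-\theta'|^\delta .
\]
The left side does not change when $y'$ is replaced by a translate. Since the leaves are dense, a translate can make the right side arbitrarily small. So the left side vanishes for all $y,y'\in\mathcal X$. If $\nu$ and $\nu'$ are invariant probability measures on $\mathcal X$, we integrate against $\nu\otimes\nu'$ and use dominated convergence to get $\int\Psi\,d\nu=\int\Psi\,d\nu'$. This proves the claim.

Every weak limit of $\fint_{B_{r_j}}\delta_{T_xy_j}\,dx$ is invariant and carried by $\mathcal X$. Being the only such measure, it is ergodic. The map which sends $(\theta,H)$ to the operator $\partial_QF(H(x),\theta+Mx):Q$ is continuous and commutes with translations. The empirical measures of the operators therefore converge to an ergodic measure.

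\emph{Step 3.} The conclusion. Normalize $|\mathcal Lw|_\gamma=1$. The maximum principle gives $\lambda|w|\leq1$, so that $|A:D^2w|\leq2$. By~\eqref{e.KS}, $|\lambda w|_\gamma\leq C$. Proposition~\ref{p.soft} with $R=\lambda^{-1/2}$ gives $\Osc(w(\theta+M\cdot),1)\leq C_\alpha\lambda^{-\alpha}$ for every $\theta$. Since $|A|_\gamma\leq C$ and $|A:D^2w|_\gamma\leq C$, the Schauder estimate on $B_1$ yields~\eqref{e.linear}.
\end{proof}

\subsection{The proof of Theorem~\ref{t.correctors}}
We can now carry out steps (I)--(III) of the introduction. Let $\widetilde V:=V-\langle V\rangle$. The symbol $\partial^a$ denotes a derivative of any order in the variables $(\theta,P)$.

\begin{proposition}\label{p.iterate}
For every multi-index $a$ and $\alpha>0$, there is $C_{a,\alpha}$ such that
\begin{equation}\label{e.final}
\big\|\partial_\lambda\partial^a\widetilde V\big\|_{L^\infty(\Tm)}+\big|\partial_\lambda\partial^a(\lambda\langle V\rangle)\big|\leq C_{a,\alpha}\lambda^{-\alpha}.
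\end{equation}
\end{proposition}

\begin{proof}
Call a function $g$ of $(\theta,P,\lambda)$ \emph{almost bounded} if $|g|_\gamma\leq C_\alpha\lambda^{-\alpha}$ for every $\alpha>0$. Sums and products of almost bounded functions are almost bounded. By~\eqref{e.leaf}, so is every derivative of $F$ evaluated at $(W,\theta)$. By Proposition~\ref{p.linear}, if $\mathcal Lw$ is almost bounded, then so are $\lambda w$ and $D^2w$.

\emph{Step 1.} We show by induction on $|a|$ that $\partial^aW$ is almost bounded. The case $a=0$ is~\eqref{e.leaf}. For $|a|\geq1$, apply $\partial^a$ to~\eqref{e.approx}. The chain rule gives
\[
\mathcal L\partial^aV=A:\partial^aP+\mathcal R_a .
\]
Here $\mathcal R_a$ is a polynomial in the $\partial^bW$ with $1\leq|b|<|a|$, whose coefficients are derivatives of $F$ at $(W,\theta)$. The right side is almost bounded by the induction hypothesis. Hence so is $\partial^aW=\partial^aP+D^2\partial^aV$.

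\emph{Step 2.} By Step~1, every derivative of $\Delta V$ in $(\theta,P)$ is almost bounded. Apply~\eqref{e.poincare} to $\partial^aV$ and to $\partial_\theta\partial^aV$. It follows that every $\partial^a\widetilde V$ is almost bounded.

\emph{Step 3.} The dependence on $\lambda$. Differentiating~\eqref{e.approx} gives $\mathcal L\partial_\lambda V=-V$. Therefore $Z:=\partial_\lambda V+\lambda^{-1}\langle V\rangle$ satisfies
\[
\mathcal LZ=-\widetilde V,\qquad Z-\langle Z\rangle=\partial_\lambda\widetilde V,\qquad\lambda\langle Z\rangle=\partial_\lambda(\lambda\langle V\rangle).
\]
By the Leibniz rule,
\[
\mathcal L\partial^aZ=-\partial^a\widetilde V+\sum_{b<a}\binom ab\,\partial^{a-b}A:D^2\partial^bZ .
\]
Every derivative of $A$ is almost bounded by Step~1. By Step~2 and induction, $\lambda\partial^aZ$ and $D^2\partial^aZ$ are almost bounded for every $a$. The first of these facts bounds the second term in~\eqref{e.final}. The second, together with~\eqref{e.poincare}, bounds the first term.
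\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.correctors}]
\emph{Step 1.} Existence. For $\alpha<1$, the right side of~\eqref{e.final} is integrable at $\lambda=0$. As $K_0$ is arbitrary, we obtain a smooth $\chi$ such that
\begin{equation}\label{e.conv}
\widetilde V\to\chi\quad\mbox{and}\quad\lambda\langle V\rangle\to\Fb\qquad\mbox{in } C^\infty_{\mathrm{loc}}(\Sd\times\Tm)\mbox{ as }\lambda\to0 .
\end{equation}
Passing to the limit in~\eqref{e.approx} gives~\eqref{e.cell}.

\emph{Step 2.} Improvement of flatness. Let $u$ be an entire solution with quadratic growth. It is $C^2$ by (b). Let $\mathcal P$ be the set of quadratic polynomials $p$ with $\Fb(D^2p)=c$, which is nonempty by~\eqref{e.ue}. Write $u_p:=p+\chi(D^2p,M\cdot)$, and take $\vartheta$ as in Lemma~\ref{l.leaf}.

We claim that for each $K_1$ there is $r_1\geq1$ with the following property. Suppose that $r\geq r_1$, $p\in\mathcal P$, $|D^2p|\leq K_1$, $0<E\leq K_1$ and $\|u-u_p\|_{L^\infty(B_r)}\leq Er^2$. Then some $p'\in\mathcal P$ satisfies
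\[
|D^2p'-D^2p|\leq C_0E\qquad\mbox{and}\qquad\|u-u_{p'}\|_{L^\infty(B_{\vartheta r})}\leq\tfrac12E(\vartheta r)^2 .
\]
Given counterexamples with $r_j\to\infty$, put $Q_j:=D^2p_j$ and define $\Gb_j$ as in Lemma~\ref{l.leaf}. Set $w_j(x):=E_j^{-1}r_j^{-2}(u-u_{p_j})(r_jx)$ and
\begin{align*}
G_j(N,x)&:=E_j^{-1}\big(F(D^2u_{p_j}(r_jx)+E_jN,r_jMx)-c\big),\\
\zeta_j^N(x)&:=E_j^{-1}r_j^{-2}\big(\chi(Q_j+E_jN,r_jMx)-\chi(Q_j,r_jMx)\big).
\end{align*}
Then $G_j(D^2w_j,\cdot)=0$ and $G_j(N+D^2\zeta_j^N,\cdot)=\Gb_j(N)$. Since $\chi$ is locally Lipschitz in $P$, we have $\zeta_j^N=O(r_j^{-2})$, uniformly for bounded $N$. By Lemma~\ref{l.compact}, the polynomial $p_j+E_jr_j^2q_j(\cdot/r_j)$ is admissible for large $j$. This proves the claim.

\emph{Step 3.} The classification. Pick $p_0\in\mathcal P$ and $E_0>0$ with $\|u-u_{p_0}\|_{L^\infty(B_R)}\leq E_0R^2$ for all $R\geq1$. Let $K_1:=|D^2p_0|+2C_0E_0$ and fix $r\geq r_1$. Apply Step~2 a total of $k$ times, starting at the radius $\vartheta^{-k}r$. This produces $p\in\mathcal P$ with $|D^2p|\leq K_1$ and $\|u-u_p\|_{L^\infty(B_r)}\leq2^{-k}E_0r^2$.

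Letting $k\to\infty$, we find $p^r\in\mathcal P$ with $|D^2p^r|\leq K_1$ and $u=u_{p^r}$ in $B_r$. The polynomials $p^r$ are bounded on $B_1$ uniformly in $r$. A limit point $p$ as $r\to\infty$ satisfies $u=u_p$ in $\Rd$.
\end{proof}

\section{The Monge--Amp\`ere equations}\label{s.MA}

We reduce Theorems~\ref{t.complex} and~\ref{t.real} to Theorem~\ref{t.correctors} by proving bounds on the Hessian. Once these are known, the following truncation applies; compare~\cite{W1}.

Given $K_2\geq1$, choose a smooth concave $\phi:\R\to\R$ which equals $\log$ on $[K_2^{-1},K_2]$ and whose derivative lies between two positive constants. The function $H\mapsto\tr\phi(H)$ is smooth and concave on Hermitian matrices, with gradient $\phi'(H)$. Write $Q^\C:=\DC(\frac12x\cdot Qx)$. If $N\geq0$, then $N^\C\geq0$ and $\tr N^\C=\frac14\tr N$. Hence both operators
\begin{equation}\label{e.trunc}
\tr\phi(I+Q^\C)-\log f(\theta)\qquad\mbox{and}\qquad\tr\phi(Q)-\log f(\theta)
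\end{equation}
satisfy the hypotheses of Theorem~\ref{t.correctors}.

\subsection{Large-scale regularity}
The cofactor matrix of a complex Hessian is divergence free. For smooth plurisubharmonic $u$ and $w$, integrating it along the segment from $w$ to $u$ gives
\begin{equation}\label{e.div}
\det\DC u-\det\DC w=\nabla\cdot\big(a\nabla(u-w)\big).
\end{equation}
Here $a$ is a real symmetric matrix field, polynomial in the two complex Hessians. If $\DC u\geq tI$, then $a\geq c(n)t^{n-1}I$. The divergence structure of the linearized real equation is applied to periodic homogenization in~\cite{CGLWZ}.

\begin{lemma}\label{l.stab}
Let $u,w\in C^\infty(\overline B_1)$ be plurisubharmonic and equal on $\partial B_1$. If $\det\DC u-\det\DC w=\nabla\cdot g$, then
\[
\|u-w\|_{L^\infty(B_1)}\leq C(n)\|g\|_{L^\infty(B_1)}^{1/n}.
\]
\end{lemma}

\begin{proof}
For $t>0$, let $\varphi:=u+t(|z|^2-1)-w$. By~\eqref{e.div}, $\nabla\cdot(a\nabla\varphi)\geq\nabla\cdot g$ with $a\geq ct^{n-1}I$. Test with $(\varphi-s)_+$ for $s\geq0$, and put $b:=t^{1-n}\|g\|_{L^\infty}$. We get
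\[
\int|\nabla(\varphi-s)_+|^2\leq Cb\int|\nabla(\varphi-s)_+|,
\]
and therefore $\int|\nabla(\varphi-s)_+|\leq Cb\,|\{\varphi>s\}|$. By the Sobolev inequality, $y(s):=\int(\varphi-s)_+$ satisfies $y\leq Cb(-y')^{1+1/(2n)}$. Since $y(0)\leq Cb$, integration shows that $y$ vanishes for $s\geq Cb$.

Thus $u-w\leq t+Ct^{1-n}\|g\|_{L^\infty}$. Optimize in $t$, and then exchange $u$ and $w$.
\end{proof}

We need two known results. First, the Dirichlet problem for $\det\DC w=1$ in a ball, with smooth boundary values, has a plurisubharmonic solution which is smooth up to the boundary~\cite{CKNS}.

Second, there are $\eta_0$ and $C_1$, depending only on $n$, with the following property. Let $p$ be a quadratic polynomial with $\frac12I\leq\DC p\leq2I$ and $\det\DC p=1$. If $w$ is smooth and plurisubharmonic in $B_1$, $\det\DC w=1$ and $|w-p|\leq\eta_0$, then
\begin{equation}\label{e.savin}
\|w-p\|_{C^3(B_{1/4})}\leq C_1\|w-p\|_{L^\infty(B_1)} .
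\end{equation}
Indeed, Savin's theorem~\cite{Sa} makes $w-p$ small in $C^{2,\alpha}(B_{1/2})$, and Schauder estimates for the linear equation solved by $w-p$ then give~\eqref{e.savin}. Savin's theorem was used for this equation in~\cite{W2}.

\begin{lemma}\label{l.MA}
For $s\in(0,1]$ there is $\kappa(n,s)>0$ such that the following holds. Let $0<r_0\leq R$, let $u\in C^\infty(\overline B_R)$ be plurisubharmonic, and let $p_0$ be a quadratic polynomial with $\DC p_0=I$. Suppose that $\|u-p_0\|_{L^\infty(B_R)}\leq\kappa R^2$ and that, for each $r\in[r_0,R]$,
\[
\det\DC u=1+\nabla\cdot g_r\quad\mbox{in } B_r,\qquad\mbox{with }|g_r|\leq\kappa r(r_0/r)^s .
\]
Then $\Osc(u-p_0,r)\leq r^2/100$ for every $r\in[r_0,R]$.
\end{lemma}

\begin{proof}
Fix $\vartheta\leq\frac14$ with $C_1\vartheta\leq\frac12$, and let $\rho_k:=\vartheta^kR$. As long as $\rho_k\geq r_0$, we construct quadratic polynomials $p_k$ with $\det\DC p_k=1$. Put $E_k:=\rho_k^{-2}\|u-p_k\|_{L^\infty(B_{\rho_k})}$.

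Suppose that $E_k\leq\eta_0$ and $\frac12I\leq\DC p_k\leq2I$. Let $w$ solve $\det\DC w=1$ in $B_{\rho_k}$, with $w=u$ on the boundary. By comparison, $|w-p_k|\leq E_k\rho_k^2$. By Lemma~\ref{l.stab} and scaling,
\[
|u-w|\leq C\kappa^{1/n}(r_0/\rho_k)^{s/n}\rho_k^2 .
\]
Let $p_{k+1}$ be the second-order Taylor polynomial of $w$ at $0$. Then~\eqref{e.savin} gives
\[
|D^2p_{k+1}-D^2p_k|\leq C_1E_k,\qquad E_{k+1}\leq\tfrac12E_k+C\kappa^{1/n}(r_0/\rho_k)^{s/n}.
\]
Summing, we find $\sum_{i\leq k+1}E_i+|D^2p_{k+1}-D^2p_0|\leq C(n,s)\kappa^{1/n}$. For small $\kappa$, the induction therefore continues. It gives $\Osc(u-p_0,r)\leq C(n,s)\kappa^{1/n}r^2$ for $r=\rho_k$, and hence for all $r\in[r_0,R]$.
\end{proof}

When $\langle f\rangle=1$, Lemma~\ref{l.ergodic} provides a smooth vector field $g$ on $\Tm$ such that
\begin{equation}\label{e.g}
f(\theta+Mx)=1+\nabla_x\cdot g(\theta+Mx).
\end{equation}

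\subsection{The proof of Theorem~\ref{t.complex}}
Fix $\lambda\in(0,1]$ and $\theta\in\Tm$. We apply to $\C^n$ the theorem of Cheng and Yau~\cite{CY} on complete K\"ahler manifolds of bounded geometry. It gives a smooth solution of
\begin{equation}\label{e.CYapprox}
\det(I+\DC v)=e^{\lambda v}f(\theta+Mz)\qquad\mbox{in }\C^n ,
\end{equation}
which is bounded in $C^2$ and for which $I+\DC v$ is uniformly positive. These bounds may depend on $\lambda$. By the maximum principle, $v$ is unique in this class and $v(z)=V(\theta+Mz)$, with $|\lambda V|+|\lambda\partial_\theta V|\leq C$.

\emph{Step 1.} We claim that $|\lambda V|\leq C\lambda^{s/2}$, where $s:=\sigma/(m+1)$. Since $\Delta v\geq-4n$, we have $V\leq e^{t\Delta}V+4nt$. Taking $t=\lambda^{-1/2}$ in~\eqref{e.heat} yields
\[
\max\lambda V-\langle\lambda V\rangle\leq C\lambda^{\sigma/2}.
\]
The function $\max\lambda V-\lambda V$ is thus nonnegative and uniformly Lipschitz on $\Tm$, with mean at most $C\lambda^{\sigma/2}$. It is therefore at most $C\lambda^{s/2}$.

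By~\eqref{e.div}, $\det(I+\DC v)-1$ is the divergence of a bounded field. Averaging~\eqref{e.CYapprox} over large balls gives $\langle e^{\lambda V}f\rangle=1=\langle f\rangle$. So $V$ vanishes somewhere, and the claim follows.

\emph{Step 2.} The estimate at a fixed scale. Let $u:=|z|^2+v$ and $R:=\lambda^{-1/2}$. On $B_r$, a function bounded by $b$ is the divergence of a field bounded by $br$. By~\eqref{e.g} and Step~1, for $1\leq r\leq R$ we have $\det\DC u=1+\nabla\cdot g_r$ in $B_r$, with
\[
|g_r|\leq C+Cr\lambda^{s/2}\leq Cr^{1-s}.
\]
Also $|v|\leq C\lambda^{s/2}R^2$. Lemma~\ref{l.MA} provides $r_0\geq2$ and $\lambda_0>0$ such that
\begin{equation}\label{e.fixedscale}
\Osc(v,r_0)\leq r_0^2/100\qquad\mbox{for all }\lambda\leq\lambda_0\mbox{ and }\theta\in\Tm .
\end{equation}

\emph{Step 3.} The Hessian bound. Let $S:=\tr\DC u$. By the arithmetic--geometric mean inequality, $S\geq c>0$. Write $\mathcal M\varphi:=\tr\big((\DC u)^{-1}\DC\varphi\big)$. The inequality of Aubin and Yau~\cite{Y}, for a flat background, reads
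\[
\mathcal M\log S\geq\frac{\tr\DC\log\det\DC u}{S}=\frac{\lambda(S-n)+\tr\DC\log f}{S}\geq-C .
\]
We know that $\sup S<\infty$. After a translation, which only changes $\theta$, we may assume that $S(0)\geq\frac12\sup S$. Let $\ell$ attain the infimum in~\eqref{e.fixedscale}, and set
\[
\Psi:=\log S-(v-\ell)-\tfrac12|z|^2 .
\]
On $\partial B_{r_0}$ we have $\Psi\leq\Psi(0)+\log2-(\frac12-\frac1{50})r_0^2<\Psi(0)$. So the maximum of $\Psi$ over $\overline B_{r_0}$ is attained at an interior point $z_1$. At that point,
\[
0\geq\mathcal M\Psi\geq-C-n+\tfrac12\tr(\DC u)^{-1}.
\]
The eigenvalues of $\DC u(z_1)$ are thus bounded below. Their product is bounded above, so $S(z_1)\leq C$. Now $\Psi(0)\leq\Psi(z_1)$ gives $S(0)\leq Ce^{r_0^2/50}$. Using the determinant once more, we conclude that
\begin{equation}\label{e.pinch}
K_2^{-1}I\leq I+\DC v\leq K_2I\qquad\mbox{in }\C^n,
\end{equation}
with $K_2$ independent of $\lambda\leq\lambda_0$ and $\theta$.

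\emph{Step 4.} The conclusion. By~\eqref{e.pinch}, $V$ is the approximate corrector, with $P=0$, of the first operator in~\eqref{e.trunc}. By~\eqref{e.conv}, $V-\langle V\rangle$ converges in $C^\infty(\Tm)$. By Step~1 and~\eqref{e.pinch}, the limit $\chi$ solves~\eqref{e.CY}.

The difference of two solutions satisfies a homogeneous linear elliptic equation on each leaf. By the strong maximum principle, it is constant on the leaf through its maximum point. That leaf is dense, which proves uniqueness. \qed

\subsection{The proof of Theorem~\ref{t.real}}
\emph{Step 1.} Existence. Let $P>0$ satisfy $\det P=\langle f\rangle$. The map $z\mapsto MP^{-1/2}\operatorname{Re}z$ on $\C^d$ satisfies~\eqref{e.D} with a different constant. Let $\chi$ be given by Theorem~\ref{t.complex} for this map and the density $f/\langle f\rangle$. Its complex Hessian is $\frac14P^{-1/2}(D^2\chi)P^{-1/2}$, where $D^2$ refers to $M$. Hence $P+\frac14D^2\chi$ is positive and has determinant $f$.

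\emph{Step 2.} Normalization of large sections. We now classify solutions, starting from their sections as in~\cite{CL}. We may assume that $\langle f\rangle=1$. By Caffarelli's theory~\cite{C1,C2}, for which see also~\cite{Fi}, an entire convex solution $u$ is strictly convex and smooth.

Choose a base point, move it to the origin and subtract the tangent plane, so that $u\geq0=u(0)$. Let $S_h:=\{u<h\}$. By John's lemma and Alexandrov's estimate, there are matrices $T_h$ of determinant one with
\begin{equation}\label{e.john}
C^{-1}\sqrt h\,T_hB_1\subseteq S_h\subseteq C\sqrt h\,T_hB_1 .
\end{equation}
In this step, constants depend only on $(f,M)$. The inradius of $S_h$ tends to infinity with $h$, so $|T_h^{-1}|=o(\sqrt h)$. By~\eqref{e.g},
\begin{equation}\label{e.gT}
\det D^2(u\circ T_h)=1+\nabla\cdot g_h,\qquad|g_h|\leq\|g\|_{L^\infty}|T_h^{-1}| .
\end{equation}
Along a sequence $h\to\infty$, the functions $h^{-1}u(\sqrt h\,T_h\cdot)$ therefore converge to a solution $w$ of $\det D^2w=1$. Its domain is convex and lies between $B_{1/C}$ and $B_C$. We have $w=1$ on the boundary and $w\geq0=w(0)$.

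By the interior estimates of Pogorelov and Calabi~\cite{Fi}, $C^{-1}I\leq D^2w\leq CI$ and $|D^3w|\leq C$ on a fixed ball around $0$. Replace $T_h$ by $T_h(D^2w(0))^{-1/2}$, which preserves~\eqref{e.john} and~\eqref{e.gT}. With $\kappa=\kappa(d,1)$ from Lemma~\ref{l.MA}, we obtain $\rho>0$ such that, for all large $h$ in the sequence,
\[
\big\|u\circ T_h-\tfrac12|\cdot|^2\big\|_{L^\infty(B_{\rho\sqrt h})}\leq\tfrac14\kappa\rho^2h .
\]

\emph{Step 3.} Descent to smaller sections. Put $K_3:=1+\|g\|_{L^\infty}/\kappa$ and $r_h:=K_3|T_h^{-1}|$. For large $h$ we have $1\leq r_h\leq\rho\sqrt h$. Apply Lemma~\ref{l.MA} to $4u(T_h\operatorname{Re}z)$, with $p_0=2|\operatorname{Re}z|^2$, $s=1$ and $r_0=r_h$. For each $r\in[r_h,\rho\sqrt h]$, it gives an affine $\ell$ such that
\[
\big|u(T_hy)-\tfrac12|y|^2-\ell(y)\big|\leq r^2/100\qquad\mbox{for } y\in B_r .
\]
Since $u(0)=0$, we have $|\ell(0)|\leq r^2/100$. Using $u\geq0$ on $|y|=r/5$, we get $|\nabla\ell|\leq r/5$. Consequently
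\begin{equation}\label{e.sections}
T_hB_{r/4}\subseteq S_{r^2/4}\subseteq T_hB_r\qquad\mbox{for } r_h\leq r\leq\rho\sqrt h .
\end{equation}
The smallest semi-axis of $T_hB_{r_h}$ is $K_3$. Hence $S_{r_h^2/4}$ has inradius at most $K_3$, which forces $r_h$ to stay bounded as $h\to\infty$. So $T_h^{-1}$ is bounded, and so is $T_h$, as its determinant is one. By~\eqref{e.sections}, $u(x)/|x|^2$ lies between two positive constants for large~$|x|$.

\emph{Step 4.} The conclusion. Repeat Steps~2 and~3 at an arbitrary base point. By the growth just proved and~\eqref{e.john}, for large $h$ the quantity $|T_h|+|T_h^{-1}|$ is bounded by a constant independent of that point. Then~\eqref{e.sections}, with $r=r_h$, gives a section lying between two concentric balls of fixed radii. Caffarelli's interior $C^{2,\alpha}$ estimate~\cite{C2} bounds $D^2u$ at the base point.

Hence $K_2^{-1}I\leq D^2u\leq K_2I$ in $\Rd$ for some $K_2$. Theorem~\ref{t.correctors}, applied to the second operator in~\eqref{e.trunc}, gives the stated form of $u$. The relations $P+D^2\chi\geq K_2^{-1}I$ and $\det(P+D^2\chi)=f$ hold on a dense leaf, and so on $\Tm$. The determinant is a null Lagrangian, so averaging them yields $P>0$ and $\det P=\langle f\rangle$. \qed

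\section{Examples}\label{s.examples}

The following examples show that~\eqref{e.D} is necessary in Theorem~\ref{t.complex}. It is also necessary in Theorem~\ref{t.real} whenever the leaves are dense.

\begin{proposition}
Suppose that~\eqref{e.D} fails for every $K$ and $\tau$. If $\Rd=\C^n$, there is a smooth positive $f$ of mean one for which~\eqref{e.CY} has no smooth solution. If $M^tk\neq0$ for all $k\neq0$, then in any dimension there are a smooth positive $f$ and a convex solution of $\det D^2u=f(Mx)$ which is not a quadratic polynomial plus a bounded function.
\end{proposition}

\begin{proof}
For smooth $\varphi$, the function $\det(I+\DC\varphi)-1$ is a divergence along the leaves. It is thus orthogonal to all smooth functions which are constant on leaves. If $M^tk=0$ for some $k\neq0$, this rules out $f=1+\frac12\cos(2\pi k\cdot\theta)$.

Otherwise, choose $k_j\in\Z^m$ with $2\leq|k_1|<|k_2|<\cdots$ such that $\xi_j:=M^tk_j$ satisfies $0<|\xi_j|\leq|k_j|^{-j}$. Let
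\[
\varphi_J(\theta):=c\sum_{j\leq J}|\xi_j|^{-1}\big(1-\cos(2\pi k_j\cdot\theta)\big).
\]
Then $D^2\varphi_J$ converges in $C^\infty(\Tm)$ to a field $H$, with $|H|\leq\frac12$ if $c>0$ is small.

In the complex case, $f:=\det(I+H^\C)$ is smooth and positive, with mean one. Suppose that $\chi$ solves~\eqref{e.CY}. The matrix $B:=I+\frac12(H^\C+\DC\chi)$ satisfies $\langle\det B\rangle=1$, as one sees by approximating $H$ by $D^2\varphi_J$. By the strict concavity of $\log\det$, we have $\det B\geq f$, with equality only where $H^\C=\DC\chi$. So equality holds everywhere, and $\Delta\chi=\tr H$. This gives $|\widehat\chi(k_j)|=c/(2|\xi_j|)\to\infty$, which is impossible.

In the real case, $\varphi_J(Mx)$ converges locally uniformly to a function $v$ with $D^2v=H(Mx)$. Then $u:=\frac12|x|^2+v$ is a convex solution for $f:=\det(I+H)$. The function $v$ is even, and $v=o(|x|^2)$ by dominated convergence. If it were a quadratic polynomial plus a bounded function, it would therefore be bounded. But $\sup v\geq2c/|\xi_j|$ for every $j$.
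\end{proof}

\end{document}
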